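\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hGamma}{\widehat{\Gamma}}
\newcommand{\hphi}{\widehat{\varphi}}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Frat}{Frat}
\DeclareMathOperator{\Tor}{Tor}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title[Subnormal self-embeddings and scale-invariant groups]{Subnormal self-embeddings and counterexamples to the Nekrashevych--Pete conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

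\begin{abstract}
Let $\Gamma$ be a finitely generated group. We prove that a family of finite-index subgroups of $\Gamma$, each isomorphic to $\Gamma$, is pulled back from a nilpotent quotient if and only if its members are subnormal of bounded defect. If the defect is at most $c$, the quotient has class at most $c$ modulo torsion. For $c=1$ and nested families this is a theorem of van Limbeek. We also show that the bound on the defect can fail for the iterates of a single self-embedding whose images intersect trivially. This disproves the conjecture of Nekrashevych--Pete that strongly scale-invariant groups are virtually nilpotent. One counterexample is solvable and has three generators, and another has property (T).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
By a \emph{copy} of a group $\Gamma$ we mean a finite-index subgroup of $\Gamma$ that is isomorphic to $\Gamma$. Groups with a proper copy are called \emph{finitely non-co-Hopfian}. The basic examples are $\bbZ^n$ and the Heisenberg group, and one would like to know to what extent nilpotent groups account for all the others.

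Van Limbeek settled this for chains of normal copies. He proved that if $\Gamma$ is finitely generated and $\Gamma_1\supsetneq\Gamma_2\supsetneq\dots$ are normal copies of $\Gamma$, then $\Gamma/\bigcap_k\Gamma_k$ is nilpotent, and abelian modulo torsion \cite[Theorem 1.1]{vL}. He asked what happens without normality \cite[Question 1.3]{vL}. Later Hurder--Lukina--van Limbeek \cite{HLvL} obtained a virtually nilpotent quotient from the iterates of a self-embedding, provided that an associated profinite group, the discriminant, is finite.

Our main result treats arbitrary families of copies, nested or not, and replaces normality by a condition that is necessary as well as sufficient. A subgroup $\Lambda\subseteq\Gamma$ is subnormal of \emph{defect at most $c$} if there is a series
$$\Lambda=\Lambda_0\trianglelefteq\Lambda_1\trianglelefteq\dots\trianglelefteq\Lambda_c=\Gamma .$$
The \emph{core} of a family of subgroups is the largest normal subgroup of $\Gamma$ contained in all of them. We index the lower central series so that $\gamma_1(G)=G$.

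\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated group, and let $\cF$ be a family of copies of $\Gamma$ with core $K$. Then $\Gamma/K$ is nilpotent if and only if the members of $\cF$ are subnormal of bounded defect.

If all of them have defect at most $c\geq1$, then $\gamma_{c+1}(\Gamma/K)$ is finite. That is, modulo torsion, $\Gamma/K$ has class at most $c$.
\end{thm}

\begin{rmk}
The last statement is optimal. Let $\Gamma$ be the group of upper unitriangular integer matrices of size $c+1$, and let $\varphi$ multiply the $(i,j)$ entry by $2^{j-i}$. The copies $\varphi^n(\Gamma)$ have defect at most $c$ and trivial core, and $\gamma_c(\Gamma)$ is infinite. Moreover ``finite'' cannot be improved to ``trivial'', by \cite[Example 2.1]{vL}.
\end{rmk}

For $c=1$ we find that one quotient controls all normal copies at once. This contains van Limbeek's theorem.

\begin{cor}\label{cor:normal}
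Let $\Gamma$ be finitely generated, and let $R$ be the intersection of all normal copies of $\Gamma$. Then $\Gamma/R$ is nilpotent and has finite commutator subgroup. In particular, if $\Gamma$ has infinitely many normal copies, then $b_1(\Gamma)>0$.
\end{cor}

There is a similar criterion for virtual nilpotency.

\begin{cor}\label{cor:virtual}
Let $\Gamma$, $\cF$ and $K$ be as in Theorem \ref{thm:main}. Then $\Gamma/K$ is virtually nilpotent if and only if there are $r,c\geq1$ such that every member of $\cF$ has a subgroup of index at most $r$ that is subnormal in $\Gamma$ of defect at most $c$.
\end{cor}

\subsection{Scale-invariant groups}
Benjamini called a finitely generated group \emph{scale-invariant} if it has a descending chain of copies with finite intersection, and he conjectured that such groups are virtually nilpotent. Nekrashevych--Pete \cite{NP} disproved this, for instance with lamplighter groups. Their chains do not come from iterating one endomorphism, which led them to the following notion.

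\begin{dfn}
A finitely generated group $\Gamma$ is \emph{strongly scale-invariant} if it has an injective endomorphism $\varphi$ such that $[\Gamma:\varphi(\Gamma)]$ and $\bigcap_n\varphi^n(\Gamma)$ are both finite.
\end{dfn}

The next statement was posed as \cite[Question 1.1]{NP} and is recorded as a conjecture in \cite{vL}.

\begin{conj}[Nekrashevych--Pete]\label{conj:NP}
Strongly scale-invariant groups are virtually nilpotent.
\end{conj}

It was proved when all $\varphi^n(\Gamma)$ are normal \cite{vL} and when the discriminant is finite \cite{HLvL}. It was proved for virtually polycyclic groups by Der\'e \cite{Dere} (see also Wardell \cite{War}), and for virtually solvable groups of finite abelian ranks by Der\'e--Pengitore \cite{DP}. In view of Corollary \ref{cor:virtual}, the conjecture predicts that the bounds $r$ and $c$ exist automatically for the family $\{\varphi^n(\Gamma)\}$. We show that they need not, even when each term is normal of index $2$ in the previous one.

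\begin{thm}\label{thm:solv}
For every prime $p$ there are a $3$-generated solvable group $\Gamma$ of exponential growth and an injective endomorphism $\varphi$ of $\Gamma$ such that $\varphi(\Gamma)$ is normal of index $p$ and $\bigcap_n\varphi^n(\Gamma)=1$. In particular, Conjecture \ref{conj:NP} is false.
\end{thm}

The conjecture remains false if ``virtually nilpotent'' is weakened to ``amenable'', or to ``finite or with positive virtual first Betti number''.

\begin{thm}\label{thm:T}
There is an infinite strongly scale-invariant group with Kazhdan's property (T).
\end{thm}

Both examples contain infinite elementary abelian groups, and we do not claim that they are finitely presented. We have not been able to answer the following.

\begin{ques}
Does Conjecture \ref{conj:NP} hold for torsion-free groups, or for finitely presented groups?
\end{ques}

\subsection{Outline of the proofs}
Theorems \ref{thm:solv} and \ref{thm:T} are proved in Section \ref{sec:ex}, which is independent of the later sections. The starting point is the affine action of the lamplighter group on $\bbF_p[\![t]\!]$ from \cite{GNS}. Nekrashevych--Pete \cite[Sections 2 and 3.1]{NP} observed that a periodic point with finite stabilizer would give strong scale-invariance, and showed that this action has no such point. Its periodic points are rational functions. We enlarge the group by a substitution of the variable $t$. The relevant fixed point then satisfies a functional equation of Mahler type that has no rational solution, and this forces its stabilizer to be trivial.

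The proof of Theorem \ref{thm:main} follows the plan of \cite{vL}. We treat nilpotent groups using Mal'cev completions (Section \ref{sec:nilp}). We then bound the nilpotency class of the finite quotients defined by $\cF$, first at almost all primes (Section \ref{sec:global}) and then at each single prime (Section \ref{sec:local}). The use of normalizers in the Mal'cev completion, of Reid's decomposition \cite{Reid}, and of the abelianization modulo $p$ comes from \cite{vL}. To dispense with chains and with normality, we use the nilpotency theorem of Gl\"ockner--Willis \cite{GW} and a new argument at almost all primes. Section \ref{sec:proofs} assembles these steps.

\section{Two examples}\label{sec:ex}

Let $p$ be a prime, and put $k=\bbF_p(\!(t)\!)$ and $\cO=\bbF_p[\![t]\!]$. Both constructions use the next two lemmas.

\begin{lem}\label{lem:fix}
Let $T$ be an additive bijection of $k^d$ with $T(t^n\cO^d)=t^{n+1}\cO^d$ for all $n$. Given $v\in\cO^d$, put $\Phi(f)=v+Tf$ and $x=\sum_{n\geq0}T^nv$. Let $\Gamma$ be a group of permutations of $k^d$ that preserves $\cO^d$ and satisfies $\Phi\Gamma\Phi^{-1}\subseteq\Gamma$. Then $\varphi(\gamma)=\Phi\gamma\Phi^{-1}$ is an injective endomorphism of $\Gamma$, and $\bigcap_n\varphi^n(\Gamma)$ fixes $x$.
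\end{lem}

\begin{proof}
We have $\Phi(x)=x$, so $\Phi^n(\cO^d)=\Phi^n(x+\cO^d)=x+t^n\cO^d$. The group $\varphi^n(\Gamma)$ preserves this set, and the intersection of these sets is $\{x\}$.
\end{proof}

\begin{lem}\label{lem:irr}
Let $a,b\in\bbF_p[w]$ be polynomials with $\deg a$ odd and $\deg b=2$. No rational function $R\in\bbF_p(w)$ satisfies $R(w)-1=a(w)R(b(w))$.
\end{lem}

\begin{proof}
A solution would be nonzero. Let $d$ be its degree, that is, the degree of the numerator minus that of the denominator. The right side has the odd degree $\deg a+2d$. If $d\geq0$, this exceeds $d$, while the left side vanishes or has degree at most $d$. If $d<0$, the left side has degree $0$.
\end{proof}

\subsection{A solvable example}
\begin{proof}[Proof of Theorem \ref{thm:solv}]
\emph{Step 1 (the group).} Let $\sigma$ be the continuous field automorphism of $k$ with $\sigma(t)=t+t^2$. It preserves the $t$-adic valuation. For $n\in\bbZ$ put $t_n=\sigma^n(t)$, so that
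\begin{equation}\label{eq:rec}
t_{n+1}=t_n(1+t_n).
\end{equation}
For $n\geq0$ this is a polynomial in $t$ of degree $2^{n+1}$, so $\sigma$ has infinite order.

Let $U\subseteq1+t\cO$ be the multiplicative group generated by all $1+t_n$, and let $V\subseteq\cO$ be the additive span of $U$. Then $V$ is a ring containing every $t_n$, and $\sigma(U)=U$. By \eqref{eq:rec} we have $t_n\in tU$ for all $n$. Hence every element of $U$ is congruent to $1$ modulo $tV$. Therefore $V=\bbF_p+tV$, and so $V\cap t\cO=tV$.

Let $\Gamma=V\rtimes(U\rtimes\langle\sigma\rangle)$ be the group of all maps
$$(v,u,n)\colon k\to k,\qquad f\mapsto v+u\,\sigma^n(f)\qquad(v\in V,\ u\in U,\ n\in\bbZ).$$
It preserves $\cO$ and is solvable of derived length at most $3$. It is generated by
$$\alpha(f)=f+1,\qquad\beta(f)=(1+t)f,\qquad\sigma .$$
Indeed, $\sigma^n\beta\sigma^{-n}$ is multiplication by $1+t_n$, and conjugating $\alpha$ by $u\in U$ gives translation by $u$. The subgroup $\langle\alpha,\beta\rangle=\bbF_p[(1+t)^{\pm1}]\rtimes\bbZ$ is the lamplighter group $(\bbZ/p)\wr\bbZ$. Thus $\Gamma$ has exponential growth and is not virtually nilpotent.

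\medskip\noindent\emph{Step 2 (the embedding).} Let $\mu(f)=tf$. Then
$$\mu\,(v,u,n)\,\mu^{-1}=(tv,\ u\,t/t_n,\ n).$$
Since $t/t_n\in U$, the group $\Gamma_1=\mu\Gamma\mu^{-1}$ consists of all $(v,u,n)\in\Gamma$ with $v\in tV$. This is the kernel of the surjective homomorphism $\Gamma\to\bbF_p$ given by $(v,u,n)\mapsto v\bmod t\cO$. So $\Gamma_1$ is normal of index $p$. Put
$$\Phi=\alpha\mu\sigma,\qquad\text{that is,}\qquad\Phi(f)=1+t\,\sigma(f).$$
Since $\alpha,\sigma\in\Gamma$, we have $\Phi\Gamma\Phi^{-1}=\Gamma_1$. Let $\varphi$ be conjugation by $\Phi$. By Lemma \ref{lem:fix}, it remains to show that the series
\begin{equation}\label{eq:x}
x=\sum_{n\geq0}t_0t_1\cdots t_{n-1},\qquad\text{which satisfies}\qquad x=1+t\,\sigma(x),
\end{equation}
has trivial stabilizer in $\Gamma$.

\medskip\noindent\emph{Step 3 (irrationality).} By \eqref{eq:rec}, the fields $\bbF_p(t_{-n})$ increase with $n$. Their union $k_0$ contains $V$ and satisfies $\sigma(k_0)=k_0$. We claim that $x\notin k_0$.

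Suppose $x\in\bbF_p(t_{-n})$ with $n\geq1$. Then $\sigma(x)$ and $t$ both lie in $\bbF_p(t_{-n+1})$, and by \eqref{eq:x} so does $x$. By induction $x=R(t)$ is a rational function of $t$, and $R(t)-1=tR(t+t^2)$. This contradicts Lemma \ref{lem:irr}.

\medskip\noindent\emph{Step 4 (the stabilizer).} By \eqref{eq:x} we have $\sigma(x)=(x-1)/t_0$ and $\sigma^{-1}(x)=1+t_{-1}x$. Hence for every $n\in\bbZ$,
$$\sigma^n(x)\in c_nx+k_0,$$
where $c_n=(t_0\cdots t_{n-1})^{-1}$ for $n\geq0$ and $c_n=t_{-1}\cdots t_{n}$ for $n<0$. In both cases $c_n\in k_0$ has valuation $-n$.

If $(v,u,n)$ fixes $x$, then $(uc_n-1)x\in k_0$, so $uc_n=1$ by Step 3. Since $u$ has valuation $0$, we get $n=0$. Then $u=1$, and finally $v=0$.
\end{proof}

\subsection{An example with property (T)}
For a ring $A$, let $\EL_n(A)$ be the group generated by the elementary $n\times n$ matrices. If $A$ is a finitely generated associative ring with unit, then $\EL_3(A)$ has property (T) by Ershov--Jaikin-Zapirain \cite[Theorem 1.1]{EJ}, and the pair $(A^2\rtimes\EL_2(A),A^2)$ has relative property (T) by Kassabov \cite[Section 2]{Kas}. We will take $A$ to be a ring of operators on $k$. No nonzero element of $A$ may send the fixed point into the ring of translations, so we now need two commuting substitutions.

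\begin{proof}[Proof of Theorem \ref{thm:T}]
\emph{Step 1 (the rings).} Let $p\geq5$ and $z=1+t$. For $s\in\bbZ[1/6]\subseteq\bbZ_p$, the binomial series defines $z^s\in1+st+t^2\cO$. Let $\Sigma=\{2^i3^j\mid i,j\in\bbZ\}$. For $r\in\Sigma$, put
$$[r]=\frac{z^r-1}{z-1}\in\cO^\times,$$
and let $\sigma_r$ be the continuous automorphism of $k$ with $\sigma_r(z)=z^r$. These automorphisms commute and preserve the valuation. Write $g=\sigma_6$ and $h=\sigma_2$. If $r,r'\in\Sigma$ and $r/r'$ is an integer, then
\begin{equation}\label{eq:geom}
[r]/[r']=1+z^{r'}+z^{2r'}+\dots+z^{r-r'}.
\end{equation}

Let $V\subseteq\cO$ be the ring generated by all $z^s$ with $s\in\bbZ[1/6]$ and all $[r]^{\pm1}$ with $r\in\Sigma$. Since $\sigma_{r'}[r]=[rr']/[r']$, we have $g(V)=h(V)=V$.

We claim that $[V:tV]=p$. Since $z^r-1=t[r]$, every $z^s$ is congruent to $1$ modulo $tV$. Given $r\in\Sigma$, choose $r'\in\Sigma$ such that $r/r'$ and $1/r'$ are integers. By \eqref{eq:geom}, $[r]/[r']\equiv r/r'$ and $[1]/[r']\equiv1/r'$ modulo $tV$. As $[1]=1$, it follows that $[r]$ is congruent to the nonzero constant $r\in\bbF_p$. Hence $V=\bbF_p+tV$, and the claim follows because $tV\subseteq t\cO$.

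Let $A$ be the ring of operators on $k$ of the form $\sum_ja_jg^j$, a finite sum over $j\in\bbZ$ with $a_j\in V$. It preserves $\cO$ and $V$, and $V=A\cdot1$. The ring $A$ is generated by $z^{\pm1}$, $[6]^{\pm1}$ and $g^{\pm1}$. Indeed, conjugating by powers of $g$ gives $z^{\pm6^n}$ and $([6^{n+1}]/[6^n])^{\pm1}$ for all $n\in\bbZ$, hence all $z^s$ and all $[6^n]^{\pm1}$. For $r\in\Sigma$ and large $n$, formula \eqref{eq:geom} then gives
$$[r]=[6^{-n}]\cdot\frac{[r]}{[6^{-n}]}\qquad\text{and}\qquad[r]^{-1}=[6^n]^{-1}\cdot\frac{[6^n]}{[r]}.$$

\medskip\noindent\emph{Step 2 (the group and the embedding).} Let $\Gamma=M_3(V)\rtimes\EL_3(A)$. It acts faithfully on $M_3(k)$ by $X\mapsto Y+EX$, where $(EX)_{ij}=\sum_lE_{il}(X_{lj})$, and it preserves $M_3(\cO)$.

The group $M_3(V)$ is the sum of six subgroups, each consisting of the matrices supported on two adjacent entries of one column. Each is the image of $A^2$ under a homomorphism $A^2\rtimes\EL_2(A)\to\Gamma$. So the pair $(\Gamma,M_3(V))$ has relative property (T). The quotient $\EL_3(A)$ has property (T), hence so does $\Gamma$. In particular, the infinite group $\Gamma$ is finitely generated.

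Put $T(f)=t\,h(f)$. Then $T(V)=tV$, and
$$TaT^{-1}=h(a)\quad(a\in V),\qquad TgT^{-1}=[6]^{-1}g .$$
Thus $TAT^{-1}=A$. If $T$ acts entrywise on $M_3(k)$, then $T\Gamma T^{-1}=M_3(tV)\rtimes\EL_3(A)$, which has index $p^9$ in $\Gamma$. Let $\Phi(X)=I+TX$. Translation by $I$ belongs to $\Gamma$, so $\Phi\Gamma\Phi^{-1}$ is also a subgroup of index $p^9$. The fixed point of $\Phi$ is $xI$, where now $x\in\cO$ is the solution of
\begin{equation}\label{eq:x2}
x=1+(z-1)\,h(x).
\end{equation}
By Lemma \ref{lem:fix}, it remains to show that $xI$ has trivial stabilizer.

\medskip\noindent\emph{Step 3 (linear independence).} The field $k_0=\bigcup_n\bbF_p(z^{1/6^n})$ contains $V$, and $g(k_0)=h(k_0)=k_0$. We claim that the elements $y_j=g^j(x)$, $j\in\bbZ$, are linearly independent in the $k_0$-vector space $k/k_0$.

Suppose first that $x\in k_0$. Choose the least integer $N\in\Sigma$ with $x\in\bbF_p(z^{1/N})$. If $N$ were even, \eqref{eq:x2} would give $x\in\bbF_p(z^{2/N})$. So $N$ is odd. Writing $x=R(w)$ with $w=z^{1/N}$, we get $R(w)-1=(w^N-1)R(w^2)$, which contradicts Lemma \ref{lem:irr}. Therefore no $y_j$ lies in $k_0$.

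Now suppose $\sum_{j\in J}a_jy_j\in k_0$, with $a_j\in k_0^\times$ and with $J$ nonempty and as small as possible. Then $|J|\geq2$. Let $i=\min J$ and normalize so that $a_i=1$. Applying $g^j$ to \eqref{eq:x2} gives $h(y_j)=(y_j-1)/(z^{6^j}-1)$. Apply $h$ to the relation and multiply by $z^{6^i}-1$. The result is a second relation in which $y_i$ has coefficient $1$. By minimality the two relations coincide, so for $j\in J$ with $j>i$,
$$\frac{h(a_j)}{a_j}=\frac{z^{6^j}-1}{z^{6^i}-1}.$$
Choose $n\geq|i|$ such that $a_j=q(w)$ is a rational function of $w=z^{1/6^n}$. Then
$$\frac{q(w^2)}{q(w)}=\frac{w^{6^{n+j}}-1}{w^{6^{n+i}}-1}.$$
Let $\Omega$ be the set of primitive $3^{n+j}$-th roots of unity in $\overline{\bbF}_p$. Squaring permutes $\Omega$ and is unramified there, since $p\geq5$. So the orders of vanishing of the left side at the points of $\Omega$ sum to zero. The right side has a simple zero at every point of $\Omega$. This contradiction proves the claim.

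\medskip\noindent\emph{Step 4 (the stabilizer).} If $Y+E(xI)=xI$, then $(E_{ij}-\delta_{ij})(x)\in V\subseteq k_0$ for all $i,j$. By Step 3, $E$ is the identity, and then $Y=0$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Profinite completions}
Let $\hGamma$ be the profinite completion of $\Gamma$. We need one consequence of the structure theory of its open self-embeddings.

\begin{thm}[Reid, Gl\"ockner--Willis]\label{thm:RGW}
Let $\Lambda$ be a copy of a finitely generated group $\Gamma$, and let $\overline\Lambda$ be the closure of its image in $\hGamma$. Then $\hGamma$ has a closed nilpotent normal subgroup $C_\Lambda$ with $\hGamma=C_\Lambda\overline\Lambda$.
\end{thm}

\begin{proof}
An isomorphism $\Gamma\to\Lambda$ induces an injective endomorphism $\hphi$ of $\hGamma$ with open image $\overline\Lambda$. By \cite[Theorems A and B]{Reid}, the set $C=\{g\mid\hphi^n(g)\to e\}$ is a closed pronilpotent normal subgroup, and
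$$\hGamma=C\rtimes\bigcap_n\hphi^n(\hGamma),\qquad\hphi(C)=C\cap\hphi(\hGamma).$$
So $\hphi$ restricts to an open self-embedding of each Sylow subgroup $C_p$ of $C$. For almost all $p$ this restriction is onto, and then $C_p\subseteq C\cap\bigcap_n\hphi^n(\hGamma)=1$. For the other primes, the direct limit of $C_p$ under $\hphi$ is a locally compact group with an open pro-$p$ subgroup and an automorphism that contracts every element to the identity. Such groups are nilpotent by the main theorem of \cite{GW}. Take $C_\Lambda=C$.
\end{proof}

\subsection{Nilpotent groups}
Write $Z_i(G)$ for the upper central series of $G$, with $Z_0(G)=1$. Fitting's theorem says that a product of two normal subgroups of class at most $a$ and $b$ has class at most $a+b$. For this and other standard facts we refer to \cite[Chapter 5]{Rob}. The next lemma is classical.

\begin{lem}\label{lem:marginal}
If $H$ is a subgroup of $G$, then $\gamma_{c+1}(HZ_c(G))=\gamma_{c+1}(H)$.
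\end{lem}

\begin{proof}
Write $Z_i=Z_i(G)$ and let $1\leq i\leq c$. Modulo $Z_{c-i}$, the group $Z_{c-i+1}$ is central, and $Z_c$ commutes with $\gamma_i(G)$. It follows by induction on $i$ that $\gamma_{i+1}(HZ_c)\subseteq\gamma_{i+1}(H)Z_{c-i}$. Take $i=c$.
\end{proof}

\begin{lem}\label{lem:class}
Let $F=DL$ be a group, where $D$ is normal and nilpotent of class at most $e$, and $L$ is a subgroup with trivial core and defect at most $c$. Then $F$ is nilpotent of class at most $ce$.
\end{lem}

\begin{proof}
Choose a series $L=L_0\trianglelefteq\dots\trianglelefteq L_c=F$. Then $L_{i+1}$ is the product of its normal subgroups $L_i$ and $D\cap L_{i+1}$. Fitting's theorem, applied in $L_{i+1}/\gamma_n(L_i)$, gives $\gamma_{n+e}(L_{i+1})\subseteq\gamma_n(L_i)$ for all $n\geq1$. Hence the normal subgroup $\gamma_{1+ce}(F)$ lies in $L$, and so it is trivial.
\end{proof}

We also use Mal'cev's theory \cite[Chapter II]{Rag}. Every finitely generated torsion-free nilpotent group is a cocompact lattice in a simply connected nilpotent Lie group $G$. A homomorphism from this lattice to $G$ extends uniquely to a continuous endomorphism of $G$. No proper connected Lie subgroup of $G$ contains a lattice of $G$. The center of $G$ is connected, and the quotient by it is simply connected.

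\begin{lem}\label{lem:normalizer}
Let $\Delta$ be a lattice in a simply connected nilpotent Lie group $H$ with center $Z$, and let $M$ be the normalizer of $\Delta$. Then $\Delta Z/Z$ and $M/Z$ are lattices in $H/Z$. In particular, there are only finitely many groups between them.
\end{lem}

\begin{proof}
The group $M$ is closed, and its identity component centralizes the discrete group $\Delta$. By uniqueness of extensions, an element that centralizes $\Delta$ is central in $H$. So the identity component of $M$ is $Z$, and $M/Z$ is discrete. Its subgroup $\Delta Z/Z$ is cocompact in $H/Z$, and therefore has finite index in $M/Z$.
\end{proof}

\section{Self-embeddings of nilpotent groups}\label{sec:nilp}

This section proves a uniform estimate that contains the nilpotent case of Theorem \ref{thm:main}. It will be applied to two different quotients of $\Gamma$.

\begin{prop}\label{prop:nilp}
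Let $N$ be a finitely generated nilpotent group and let $c\geq1$. There is an integer $B$ such that
$$[\gamma_{c+1}(N):\varphi(\gamma_{c+1}(N))]\leq B$$
for every endomorphism $\varphi$ of $N$ whose image has finite index and defect at most $c$.
\end{prop}

\begin{proof}
\emph{Step 1 (removing torsion).} The endomorphism of $N/\Tor(N)$ induced by $\varphi$ satisfies the same hypotheses. Passing to this quotient divides the index in question by at most $|\Tor(N)|$, which is finite. So we may assume that $N$ is torsion-free.

\medskip\noindent\emph{Step 2 (a series of lattices).} Realize $N$ as a lattice in a simply connected nilpotent Lie group $G$, and extend $\varphi$ to $G$. The image of the extension contains the lattice $\varphi(N)$, so it is all of $G$. Hence $\varphi$ is an automorphism of $G$. Applying $\varphi^{-1}$ to a subnormal series from $\varphi(N)$ to $N$ gives lattices
$$N=\Delta_0\trianglelefteq\Delta_1\trianglelefteq\dots\trianglelefteq\Delta_c=\varphi^{-1}(N).$$

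\medskip\noindent\emph{Step 3 (finiteness modulo centers).} Write $Z_i=Z_i(G)$. We claim that $\Delta_iZ_i/Z_i$ belongs to a finite set of lattices in $G/Z_i$ that does not depend on $\varphi$. This is clear for $i=0$. Assume it for $i$, and let $\Delta$ be the image of $\Delta_i$ in $H=G/Z_i$. The image of $\Delta_{i+1}$ in $H$ contains and normalizes $\Delta$. By Lemma \ref{lem:normalizer}, its image in $H/Z_1(H)=G/Z_{i+1}$ is one of finitely many lattices determined by $\Delta$. This proves the claim.

\medskip\noindent\emph{Step 4 (conclusion).} By Lemma \ref{lem:marginal}, $\gamma_{c+1}(\Delta_c)=\gamma_{c+1}(\Delta_cZ_c)$. So by Step 3 there are only finitely many possibilities for $\gamma_{c+1}(\Delta_c)$. Each contains $\gamma_{c+1}(N)$ with finite index, because $N$ has finite index in the finitely generated nilpotent group $\Delta_c$. Finally, applying $\varphi$ shows that
$$[\gamma_{c+1}(\Delta_c):\gamma_{c+1}(N)]=[\gamma_{c+1}(N):\varphi(\gamma_{c+1}(N))].\qedhere$$
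\end{proof}

\section{The nilpotency class at almost all primes}\label{sec:global}

In this section and the next, $\Gamma$ is finitely generated and $\cF$ is a family of copies of $\Gamma$ of defect at most $c\geq1$. For $\Lambda\in\cF$, let $F_\Lambda$ be the quotient of $\Gamma$ by the core of $\Lambda$. It is finite, so it is also a quotient of $\hGamma$.

By Theorem \ref{thm:RGW}, $F_\Lambda$ is the product of the images of $C_\Lambda$ and $\Lambda$. So it is nilpotent by Lemma \ref{lem:class}, and it is the direct product of its Sylow subgroups $F_\Lambda^{(p)}$. The image of $\Lambda$ splits in the same way. Hence the image of $\Lambda$ in each $F_\Lambda^{(p)}$ has trivial core and defect at most $c$.

\begin{prop}\label{prop:global}
There is an integer $B$ such that $F_\Lambda^{(p)}$ has class at most $c$ for all $\Lambda\in\cF$ and all primes $p>B$.
\end{prop}

\begin{proof}
Let $B$ be given by Proposition \ref{prop:nilp} for $N=\Gamma/\gamma_{c+2}(\Gamma)$. Fix $p>B$ and $\Lambda\in\cF$. Write $P=F_\Lambda^{(p)}$, and let $\varphi$ be a self-embedding of $\Gamma$ with image $\Lambda$.

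There are finitely many homomorphisms $\Gamma\to P$. Let $E$ be the quotient of $\Gamma$ by the intersection of their kernels. It is a finite $p$-group that maps onto $P$, and $\varphi$ induces an endomorphism $\psi$ of $E$. For large $n$, the groups $C=\ker\psi^n$ and $Q=\psi^n(E)$ do not depend on $n$, and $E=C\rtimes Q$.

The $p$-group $W=\gamma_{c+1}(E)/\gamma_{c+2}(E)$ is a quotient of $\gamma_{c+1}(N)$, compatibly with $\varphi$ and $\psi$. So $[W:\psi(W)]\leq B<p$, and $\psi$ is bijective on $W$. Since a power of $\psi$ kills $C$, we obtain
\begin{equation}\label{eq:drop}
C\cap\gamma_{c+1}(E)\subseteq\gamma_{c+2}(E).
\end{equation}

Put $C_0=C$ and $C_{i+1}=[C_i,E]$. The image of $C$ in $E/C_i$ lies in $Z_i(E/C_i)$, so Lemma \ref{lem:marginal} gives
\begin{equation}\label{eq:split}
\gamma_{i+1}(E)\subseteq C_iQ .
\end{equation}
Now $C_c\subseteq C\cap\gamma_{c+1}(E)$. By \eqref{eq:drop} and \eqref{eq:split},
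$$C_c\subseteq C\cap C_{c+1}Q=C_{c+1}=[C_c,E].$$
As $E$ is nilpotent, $C_c=1$. Using \eqref{eq:split} again, $\gamma_{c+1}(E)\subseteq Q\subseteq\psi(E)$. Thus $\gamma_{c+1}(P)$ lies in the image of $\Lambda$ in $P$, which has trivial core. So $\gamma_{c+1}(P)=1$.
\end{proof}

\section{The nilpotency class at one prime}\label{sec:local}

To handle the remaining primes, we replace the groups $C_\Lambda$ by one nilpotent normal subgroup that does not depend on $\Lambda$.

\begin{prop}\label{prop:local}
For each prime $p$, the class of $F_\Lambda^{(p)}$ is bounded independently of $\Lambda\in\cF$.
\end{prop}

\begin{proof}
The group $W=\Gamma/[\Gamma,\Gamma]\Gamma^p$ is finite. So there are $\Lambda_1,\dots,\Lambda_r\in\cF$ such that the image of $D=C_{\Lambda_1}\cdots C_{\Lambda_r}$ in $W$ contains the image of $C_\Lambda$ for every $\Lambda\in\cF$. By Fitting's theorem, $D$ is a nilpotent normal subgroup of $\hGamma$. Let $e$ be its class.

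Fix $\Lambda\in\cF$, and let $C'$, $D'$ and $L$ be the images of $C_\Lambda$, $D$ and $\Lambda$ in $P=F_\Lambda^{(p)}$. The Frattini quotient $P/\Frat(P)$ is a quotient of $W$, so $C'\subseteq D'\Frat(P)$. Since $P=C'L$, we get $P=D'L\Frat(P)$, and hence $P=D'L$. By Lemma \ref{lem:class}, $P$ has class at most $ce$.
\end{proof}

\section{Proofs of the main theorem and its corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma/K$ is nilpotent of class $s$, then for each $\Lambda\in\cF$ the groups $\Lambda\gamma_i(\Gamma)$, $1\leq i\leq s+1$, form a subnormal series. So $\Lambda$ has defect at most $s$.

Conversely, suppose all members of $\cF$ have defect at most $c$. By Propositions \ref{prop:global} and \ref{prop:local}, there is $s$ such that every $F_\Lambda$ has class at most $s$. Since $\Gamma/K$ embeds in $\prod_\Lambda F_\Lambda$, it is nilpotent of class at most $s$.

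Let $B$ be given by Proposition \ref{prop:nilp} for $N=\Gamma/\gamma_{s+1}(\Gamma)$, and put $m=B!$. Each $\Lambda\in\cF$ is the image of a self-embedding of $\Gamma$, which descends to $N$. Hence for all $g\in\gamma_{c+1}(\Gamma)$ we have $g^m\in\Lambda\gamma_{s+1}(\Gamma)=\Lambda$. These powers generate a normal subgroup of $\Gamma$, so they lie in $K$. Therefore $\gamma_{c+1}(\Gamma/K)$ is a finitely generated nilpotent group of finite exponent, and so it is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Apply Theorem \ref{thm:main}, with $c=1$, to the family of all normal copies. If $b_1(\Gamma)=0$, then $\Gamma/R$ has finite abelianization and finite commutator subgroup. It is then finite, and only finitely many subgroups of $\Gamma$ contain $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:virtual}]
Suppose $\Gamma/K$ has a normal subgroup $N/K$ of index $r$ that is nilpotent of class $s$. For $\Lambda\in\cF$, the group $\Lambda\cap N$ has index at most $r$ in $\Lambda$ and defect at most $s+1$ in $\Gamma$.

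Conversely, suppose $r$ and $c$ are as in the statement. Let $\Gamma_0$ be the intersection of all subgroups of $\Gamma$ of index at most $r$. It is normal, has finite index, and is mapped into itself by every endomorphism of $\Gamma$. Let $\Lambda=\varphi(\Gamma)\in\cF$, with $\varphi$ injective, and let $\Lambda'\subseteq\Lambda$ have index at most $r$ in $\Lambda$ and defect at most $c$ in $\Gamma$. Then $\varphi(\Gamma_0)$ is a normal subgroup of $\Lambda'$. So it has defect at most $c+1$ in $\Gamma$, and hence in $\Gamma_0$.

Apply Theorem \ref{thm:main} to these copies of $\Gamma_0$. We obtain $n$ such that $\gamma_n(\Gamma_0)\subseteq\Lambda$ for all $\Lambda\in\cF$. Since $\gamma_n(\Gamma_0)$ is normal in $\Gamma$, it lies in $K$. Thus $\Gamma/K$ is virtually nilpotent.
\end{proof}

\begin{thebibliography}{HLvL21}

\bibitem[Der22]{Dere} J.~Der\'e, \emph{Strongly scale-invariant virtually polycyclic groups}, Groups Geom. Dyn. \textbf{16} (2022); arXiv:2103.05938.

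\bibitem[DP25]{DP} J.~Der\'e and M.~Pengitore, \emph{Automorphism groups of solvable groups of finite abelian ranks}, arXiv:2506.07991.

\bibitem[EJ10]{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[GW21]{GW} H.~Gl\"ockner and G.~A.~Willis, \emph{Locally pro-$p$ contraction groups are nilpotent}, J. Reine Angew. Math. \textbf{781} (2021), 85--103.

\bibitem[GNS00]{GNS} R.~I.~Grigorchuk, V.~V.~Nekrashevych and V.~I.~Sushchanskii, \emph{Automata, dynamical systems, and groups}, Proc. Steklov Inst. Math. \textbf{231} (2000), 128--203.

\bibitem[HLvL21]{HLvL} S.~Hurder, O.~Lukina and W.~van Limbeek, \emph{Cantor dynamics of renormalizable groups}, Groups Geom. Dyn. \textbf{15} (2021); arXiv:2002.01565.

\bibitem[Kas07]{Kas} M.~Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. \textbf{170} (2007), 297--326.

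\bibitem[NP11]{NP} V.~Nekrashevych and G.~Pete, \emph{Scale-invariant groups}, Groups Geom. Dyn. \textbf{5} (2011), 139--167.

\bibitem[Rag72]{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Rei14]{Reid} C.~D.~Reid, \emph{Endomorphisms of profinite groups}, Groups Geom. Dyn. \textbf{8} (2014), 553--564; numbering as in arXiv:1112.3916.

\bibitem[Rob96]{Rob} D.~J.~S.~Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem[vL21]{vL} W.~van Limbeek, \emph{Structure of normally and finitely non-co-Hopfian groups}, Groups Geom. Dyn. \textbf{15} (2021), 465--489; numbering as in arXiv:1710.02179.

\bibitem[War24]{War} D.~Wardell, \emph{An elementary proof of the Benjamini--Nekrashevych--Pete conjecture for the semi-direct products $\bbZ^n\rtimes\bbZ$}, arXiv:2405.03445.

\end{thebibliography}

\end{document}
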